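\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{main}{Theorem}
\newtheorem*{mainc}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Pee{\mathbb{P}}
\def\bk{\mathbf{k}}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\cY{\mathcal{Y}}
\def\fL{\mathfrak{L}}
\def\ov{\overline}
\def\Car{\operatorname{C}}
\def\dlog{\operatorname{dlog}}
\def\Der{\operatorname{Der}}
\def\Ker{\operatorname{Ker}}
\def\Img{\operatorname{Im}}
\def\Hom{\operatorname{Hom}}
\def\Sym{\operatorname{Sym}}
\def\Res{\operatorname{Res}}
\def\Def{\operatorname{Def}}
\def\hgt{\operatorname{ht}}
\def\ad{\operatorname{ad}}

\title{Principal Bundles with Exceptional Structure Group:\\
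Irrationality of the Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $X$ be a smooth projective complex curve of genus $g\geq 2$, let $G$ be a
simple complex algebraic group, and let $d\in\pi_1(G)$. The moduli space
$\mathcal M_X(G,d)$ of semistable $G$-bundles of topological type $d$ is a
normal, unirational projective variety. This paper is concerned with the
question of whether it is rational, when $G$ is of type $G_2$, $F_4$, $E_6$,
$E_7$ or $E_8$.

For the classical groups there are several positive results. King and Schofield
\cite{KS} proved that the moduli space of vector bundles with fixed determinant
is rational if the rank and degree are coprime, and Biswas and Hoffmann
\cite{BH1} proved the rationality of certain moduli stacks of symplectic
bundles. The search for an obstruction has centered on the Brauer group.
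Biswas, Hogadi and Holla showed that it vanishes for a desingularization of the
moduli space, both for vector bundles and for $PGL_n$-bundles \cite{BHH1,BHH2}.
For $G_2$, $F_4$ and $E_8$, it follows from \cite{BHo} that even the Brauer group
of the regularly stable locus is zero when $g\geq3$. We know of no earlier
result which decides the question for an exceptional group and a curve of genus
at least two.

Recall that a variety is \emph{retract rational} if the identity map of some
dense open subset factors through an open subset of an affine space. Stably
rational varieties have this property. We shall prove the following.

\begin{main}
Let $G$ be a simple group of exceptional type. There is an integer $g_0$ such
that, if $X$ is a very general complex curve of genus $g\geq g_0$, then
$\mathcal M_X(G,d)$ is not retract rational for any $d\in\pi_1(G)$.
\end{main}

\begin{mainc}
For such a curve, $\mathcal M_X(G,d)$ is unirational but not stably rational. The
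same holds for the moduli space of semistable $G$-Higgs bundles of type $d$.
\end{mainc}

The second statement follows because the Higgs moduli space is birational to the
cotangent bundle of the smooth locus of $\mathcal M_X(G,d)$. The integer $g_0$
given by the proof is large, and we do not estimate it. The proof gives no
information in small genus.

The obstruction is $p$-adic, with $p=2$, $3$ or $5$ according to the group. We
construct a $G$-bundle, defined over a valued field $K$ of residue
characteristic $p$, which cannot be joined to a constant bundle by a chain of
rational curves over $K$. Its Rost invariant is a class in $H^3(K(X),\Z/p)$,
and it becomes a symbol over an extension of degree prime to $p$. The
logarithmic derivative of this class is therefore a decomposable $3$-form. The
kernel of the form is a foliation, which we view as a connection with zero
$p$-curvature along the reduction of the curve. Suppose that the formal group of
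the Jacobian has a one-dimensional subquotient of large height. Then the
eigenvalues of the connection satisfy equations in which a high power of
Frobenius is equal to a differential expression of bounded complexity. Along a
rational curve the two sides cannot have the same degree unless the eigenvalues
are constant. Enough constant eigenvalues determine the $3$-form attached to a
fiber of the bundle, so that this form can never become zero.

Several parts of this argument have precedents. Differential forms in
characteristic $p$ were introduced into rationality questions by Koll\'ar
\cite{Ko1}. Totaro \cite{To} combined them with the specialization method of
Voisin \cite{Vo} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP}. They have
recently been applied to $R$-equivalence in \cite{A1}, and to classifying spaces
of infinitesimal group schemes in \cite{UDF}. The passage from mod $p$ Galois
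cohomology to forms on a special fiber is due to Bloch and Kato \cite{BK}; Bloch
and Esnault \cite{BE} used it to detect classes at the generic point. We follow a
rational curve through a chain of valuations, as in the specialization of
$R$-equivalence \cite{Ko2}. Finally, the equations for the eigenvalues resemble
those of wound unipotent groups, and the scarcity of their solutions is in the
spirit of Oesterl\'e \cite{Oe}.

The paper is arranged as follows. Section 1 contains the facts we need about the
Rost invariant and about logarithmic forms. In Section 2, we describe an
auxiliary curve $Y$ over a $p$-adic field and study connections on its
reduction. In Section 3, we degenerate $X$ to a curve with many tails isomorphic
to $Y$, attach differential forms to a bundle, and single out a class of bundles
which we call marked. Section 4 contains the degree estimate, which is the heart
of the proof. In Section 5, we show that marked bundles remain marked along
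rational curves and deduce the theorem. The curve $Y$ is constructed in the
appendix.

\section{Preliminaries}

\subsection{Notation}

We take $G$ to be split, write $G_{\ad}$ for its adjoint group, and set
$$p=2 \text{ for } G_2,\ E_6;\qquad p=3 \text{ for } F_4,\ E_7;\qquad
p=5 \text{ for } E_8.$$
If $L$ is a field containing $\ov\Q$, we write $H^n(L)=H^n(L,\Z/p)$. We fix a
primitive $p$-th root of unity $\zeta$ and identify $H^n(L)$ with $K^M_n(L)/p$,
by the norm residue theorem \cite{Voe}. Symbols are written $(f_1,\dots,f_n)$.
A \emph{$p$-symbol} is a class which becomes a symbol over a finite extension of
degree prime to $p$.

The letter $k_0$ denotes an algebraically closed field of characteristic $p$, and
$\Lambda$ denotes a separable algebraic extension of a finitely generated
extension of $k_0$. Forms and derivations on $\Lambda$ are relative to $k_0$. A
form is \emph{logarithmic} if it is a sum of forms
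$\dlog f_1\wedge\dots\wedge\dlog f_n$. The Cartier operator $\Car$ is defined on
closed forms. It kills exact forms, fixes logarithmic forms, and satisfies
$\Car(f^p\omega)=f\Car\omega$. On a curve with separating variable $z$ and
$\partial=d/dz$,
\begin{equation}\label{cartier}
(\Car(f\,dz)/dz)^p=-\partial^{p-1}f .
\end{equation}

\subsection{The Rost invariant}

For $a\in L^*$, let $T_a$ be the norm one torus of $L[\alpha]/(\alpha^p-a)$. Thus
$H^1(L,T_a)$ is the quotient of $L^*$ by the norms. The following lemma collects
known results, for which see \cite{GMS,Ga2}.

\begin{lemma}\label{rost}
There is an invariant $\theta\colon H^1(L,G_{\ad})\to H^3(L)$, and there are
$G$-torsors $E(a,b,c)$ for $a,b,c\in L^*$, with the following properties.
\begin{enumerate}
\item[\rm (i)] Every value of $\theta$ is a $p$-symbol.
\item[\rm (ii)] $\theta(E(a,b,c))=(a,b,c)$. The isomorphism class of $E(a,b,c)$
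is unchanged by monomial substitutions in $SL_3(\Z)$.
\item[\rm (iii)] A pair of $T_a$-torsors on an $L$-scheme functorially determines
a $G$-torsor. Over a field, the pair with classes $b,c$ determines $E(a,b,c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $G$ be $G_2$, $F_4$ or $E_8$, and let $\theta$ be the $p$-primary part
of the Rost invariant. It has order $p$ \cite{GMS}. The group $G$ contains a
subgroup $A\cong(\Z/p)^3$ on which its normalizer acts through $SL_3(\F_p)$
\cite{Al,Gr}. The centralizer $H$ of a nontrivial element of $A$ is of the form
$(SL_p\times SL_p)/\mu_p$. The group $A$ is generated by the center of $H$ and by
two elements whose images in each $PGL_p$ are a diagonal matrix and a cyclic
permutation matrix, together generating the standard subgroup $(\Z/p)^2$. Let
$E(a,b,c)$ be induced from the $A$-torsor with Kummer classes $a,b,c$.

The index of the Weyl group of $H$ in that of $G$ is $3$, $32$ or $48384$, and
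so is prime to $p$. Since every $G$-torsor reduces to the normalizer of a maximal
torus, it reduces to $H$ over an extension of degree prime to $p$. Over a further
such extension, the algebra of degree $p$ defined by $H\to PGL_p$ is cyclic, and
hence comes from $A$. The kernel of $H\to PGL_p$ twists to a group $SL_1(D)$,
all of whose torsors come from its center. Thus the given torsor comes from $A$.
In particular the restriction of $\theta$ to $A$ is nonzero. A normalized
invariant of $A$ of degree three is a multiple of $(a,b,c)$, so (i) and (ii) hold
after rescaling $\theta$.

The permutation element $\sigma\in A$ normalizes the diagonal torus $T$ of $H$,
and $A=\langle\sigma\rangle\times T^\sigma$. It makes the cocharacter lattice a
free $\Z[\zeta]$-module of rank two. Hence the twist of $T$ by $a$ is $T_a^2$,
and $T^\sigma$ is the subgroup $\mu_p^2$. Choosing the coordinates on $A$
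accordingly, we obtain (iii).

For $E_6$ and $E_7$, the $p$-primary part of the Rost invariant again has order
$p$, and the center has order prime to $p$. An adjoint torsor lifts to the simply
connected group over an extension $L'/L$ of degree prime to $p$, and two lifts
become isomorphic over another such extension. We define $\theta$ by taking the
invariant of a lift, applying corestriction, and dividing by $[L':L]$. The
inclusions $G_2\subset E_6$ and $F_4\subset E_7$ have Dynkin index one, which
gives (ii) and (iii). For the simply connected groups, the maps
$$H^1(L,F_4\times\mu_3)\to H^1(L,E_6),\qquad
H^1(L,E_6\rtimes\mu_4)\to H^1(L,E_7)$$
are surjective \cite{Ga1}, and $F_4\times\mu_3\to E_7$ factors through
$F_4\times\mathbb G_m$. So in both cases every torsor comes from $F_4$ over an
extension of degree prime to $p$. This proves (i) for $E_7$. It also proves (i)
for $E_6$, since the mod $2$ Rost invariant of $F_4$ is the symbol $f_3$ of an
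Albert algebra \cite{GMS}.
\end{proof}

We shall also use Rost's compatibility theorem \cite[Part I, \S\S11--12]{GMS}.
For a torsor over a discrete valuation ring containing $\ov\Q$, it says that the
invariant of the generic fiber has residue zero and specializes to the invariant
of the closed fiber.

\subsection{Three-forms and their kernels}

Let $R=\Lambda$, or more generally let $R=\Lambda\otimes_{k_0}B$, where $B$ is a
local $k_0$-algebra with residue field $k_0$ whose nonunits are nilpotent. In the
second case, forms and derivations are relative to $B$.

\begin{defn}
A closed $3$-form $e$ on $R$ is \emph{integrable} if it is nonzero modulo the
maximal ideal, and if
$$\cD=\{D\in\Der R:\iota_De=0\}$$
is a direct summand of corank three which is closed under brackets and $p$-th
powers. We let $\fL(e)$ be the quotient by $\cD$ of the normalizer of $\cD$ in
$\Der R$. It is a restricted Lie algebra.
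\end{defn}

Contraction with $e$ identifies $\Der R/\cD$ with a direct summand of the module
of $2$-forms. If $\iota_\xi e$ is closed, then the Lie derivative of $e$ along
$\xi$ vanishes, so that $\xi$ defines an element of $\fL(e)$.

If $R=\Lambda$, let
$$F(e)=\{f\in\Lambda: df\wedge e=0\}$$
be the field of constants of $\cD$. By Jacobson's Galois theory,
$[F(e):\Lambda^p]=p^3$ and $\fL(e)=\Der(F(e)/\Lambda^p)$. When we say that
elements of $\fL(e)$ are \emph{independent}, we mean linearly independent over
$F(e)$, or equivalently over $\Lambda$ in $\Der\Lambda/\cD$.

Now let $\Lambda=\kappa(s)$. A $k_0$-linear combination $Q$ of logarithmic forms
can be written uniquely as $\dlog s\wedge\rho+Q'$, where $\rho$ and $Q'$ are
regular at $s=0$ and do not involve $ds$. We call $\rho(0)$ the \emph{residue}
and $Q(0)=Q'(0)$ the \emph{value} of $Q$ at $0$. Both are forms on $\kappa$, and
$Q$ is regular at $0$ if and only if its residue vanishes. At $\infty$ we use the
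parameter $1/s$.

\begin{lemma}\label{regular}
Let $e$ be an integrable logarithmic form on $\kappa(s)$ which is regular at $0$,
with $e(0)\neq0$. Suppose that $Q=\iota_\xi e$ is a $k_0$-linear combination of
logarithmic forms. Then $Q$ is regular at $0$, and $\xi$ has a representative
which is regular at $0$ and kills $s$. Moreover $Q(0)=\iota_{\xi(0)}e(0)$.
\end{lemma}

\begin{proof}
The kernel $\cD$ is a subbundle at $0$. Since $e(0)\ne0$, it has a complement
spanned by derivations of $\kappa$, and it contains a regular derivation $D$ with
$Ds=1$. We have $\iota_DQ=0$, and the polar part of the terms of this equation
not involving $ds$ is $\rho(0)/s$. Thus $Q$ is regular. Take the representative
of $\xi$ which lies in the complement.
\end{proof}

For such representatives, evaluation at $0$ commutes with brackets and $p$-th
powers.

\section{An auxiliary curve}

\subsection{The curve and its differentials}

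Let $h\geq4$ be an integer, to be chosen in Section 4, and let $q=p^h$. Let $\cF$
be the Lubin--Tate formal group of height $h$ with logarithm
$$\ell(t)=\sum_{n\geq0}t^{q^n}/p^n .$$
We also regard $\cF$ as a $p$-divisible group, with dual $\cF^\vee$. The
\emph{local-local part} of a $p$-divisible group is the quotient of its connected
part by its multiplicative part.

\begin{proposition}\label{curve}
There are an algebraically closed field $k_0$ of characteristic $p$, of the
cardinality of the continuum, and a smooth projective curve $\cY$ over $W(k_0)$,
with closed fiber $Y_0$ and Jacobian $J$, such that:
\begin{enumerate}
\item[\rm (i)] The local-local part of $J[p^\infty]$ is $(\cF\times\cF^\vee)^3$.
\item[\rm (ii)] If $d\varphi_1,d\varphi_2,d\varphi_3$ is a basis of the subspace
$\Ker\Car\cap\Img\Car$ of $H^0(Y_0,\Omega^1)$, then the three forms
$\Car(\varphi_i\,d\varphi_l)$, $i<l$, are regular and are linearly independent
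modulo $\Car H^0(Y_0,\Omega^1)$.
\end{enumerate}
\end{proposition}

The proof is given in the appendix. That the subspace in (ii) has dimension
three follows from (i), by Lemma~\ref{HT} below.

Let $k$ be the completion of an algebraic closure of $W(k_0)[1/p]$, with
valuation ring $\cO$ and valuation $v$, normalized by $v(p)=1$. Let $Y=\cY_k$, and
fix a section $y_0$ of $\cY$. We set
$$\ov\cO=\cO/p^{1/p}\cO,\qquad \pi^{q-1}=-p .$$
Modulo the maximal ideal, $\ell(\pi T)/\pi\equiv T-T^q$. Thus the points of
$\cF[p](\cO)$ have parameters $\pi T$, where the reduction of $T$ runs over
$\F_q$.

Let $J_0$ be the closed fiber of $J$, and let $B$ be a local $k_0$-algebra with
nilpotent nonunits. A point $P\in J_0[p](B)$ is a line bundle on $Y_0\otimes B$
whose $p$-th power is trivial. The $p$-th power of a generator at the generic
point is then a function $u$, and we set
$$\dlog P=\dlog u\in H^0(Y_0,\Omega^1)\otimes B,$$
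the differential being relative to $B$. The group $J_0[p]$ is the product of its
\'etale, multiplicative and local-local parts. Let $t_i(P)\in B$ be the parameter
of the component of $P$ in the $i$-th copy of $\cF[p]$, so that $t_i(P)^q=0$.

Choose a basis $\Gamma$ of $J[p](\cO)$ adapted to the filtration of $J[p]$ and to
the decomposition in (i). It contains a subset $\Gamma_{\rm et}$ lifting a basis
of the \'etale quotient, and subsets $\Gamma_1,\Gamma_2,\Gamma_3$ of the connected
part lifting bases of the three copies of $\cF[p]$. The remaining elements lie in
the connected part and have trivial component in $\cF^3$. For
$\gamma\in\Gamma_i$, let $\tau_\gamma\in\F_q$ be the reduction of its parameter
divided by $\pi$.

\begin{lemma}\label{HT}
The space $H^0(Y_0,\Omega^1)$ has a basis consisting of forms $\omega_\gamma$
$(\gamma\in\Gamma_{\rm et})$, $\eta_{ij}$ and $\eta_i^*$
$(1\leq i\leq3,\ 0\leq j\leq h-2)$, such that
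$$\Car\omega_\gamma=\omega_\gamma,\qquad \Car\eta_{i,j+1}=\eta_{ij},\qquad
\Car\eta_{i0}=\Car\eta_i^*=0,$$
and such that, for every $P$ as above,
$$\dlog P=\sum_\gamma n_\gamma(P)\,\omega_\gamma
+\sum_{i,j}t_i(P)^{p^{j+1}}\eta_{ij}+\sum_i\varepsilon_i(P)\,\eta_i^* .$$
Here the $n_\gamma(P)\in\F_p$ are the coordinates of the \'etale component, and
$\varepsilon_i(P)$ depends only on the component in the $i$-th copy of
$\cF^\vee[p]$ and satisfies $\varepsilon_i(P)^p=0$.
\end{lemma}

\begin{proof}
The map $\dlog$ is the Hodge--Tate map of $J_0[p]$, that is, its universal
homomorphism to a vector group \cite{MM,Co}. So it identifies the dual of
$H^0(Y_0,\Omega^1)$ with $\Hom(J_0[p],\mathbb G_a)$, the Lie algebra of the
Cartier dual. The \'etale factor contributes the functions $n_\gamma$, and the
multiplicative factor contributes nothing. For $\cF[p]$ over $k_0$, the additive
functions have the basis $t^p,\dots,t^{q/p}$. For $\cF^\vee[p]$ they form the
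one-dimensional Lie algebra of $\cF$, whose $p$-operation is zero. This gives the
basis and the formula. If $f=\partial u/u$, then $\partial^{p-1}f+f^p=0$.
Comparing coefficients in this identity and using \eqref{cartier} gives the
action of $\Car$.
\end{proof}

Apply this with $B=\cO/p$, and then reduce to $\ov\cO$. For $P\in J[p](\cO)$ the
terms $\varepsilon_i(P)\eta_i^*$ disappear, and the coefficient of $\eta_{ij}$
has valuation at least $p^{j+1}/q$. This is the reason for working modulo
$p^{1/p}$.

\subsection{Connections with zero $p$-curvature}

Let $\fL$ be a restricted Lie algebra over $k_0$ with a valuation
$v\colon\fL\to[0,\infty]$. By this we mean a valuation of the $k_0$-vector space
$\fL$, infinite only at $0$, such that
$$v([Z,Z'])\geq v(Z)+v(Z'),\qquad v(Z^p)\geq p\,v(Z).$$
Fix a separating variable $z$ on $Y_0$, and identify a form $f\,dz$ with the
function $f$. For $\Xi\in\fL\otimes k_0(Y_0)$, the $p$-curvature
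$(\partial-\Xi)^p$ is an element of $\fL\otimes k_0(Y_0)$.

\begin{lemma}\label{pcurv}
Let $\Xi=\sum\Xi_\gamma\omega_\gamma+\sum\Xi_{ij}\eta_{ij}$, where all of the
coefficients have positive valuation and $\Xi_{i0}^{q/p}=0$. Suppose that
$(\partial-\Xi)^p=0$. Then $\Xi_\gamma=0$, the elements
$\Xi_{10},\Xi_{20},\Xi_{30}$ commute, and $\Xi_{ij}=\Xi_{i0}^{p^j}$.
\end{lemma}

\begin{proof}
We may replace $\Xi$ by $-\Xi$. By Jacobson's formula and \eqref{cartier},
\begin{equation}\label{jacobson}
\Big(\partial+\sum_rZ_rf_r\Big)^p=\sum_rZ_r^pf_r^p-\sum_rZ_r(\Car f_r)^p
+\sum_{r<r'}[Z_r,Z_{r'}]\,\beta(f_r,f_{r'})+\cdots ,
\end{equation}
where $\beta$ is a universal bidifferential expression and the omitted terms are
multiples of brackets of length at least three in the $Z_r$. We can compute
$\beta$ in the Lie algebra of strictly upper triangular $3\times3$ matrices. There
the connection $\partial+E_{12}\,\partial\varphi+E_{23}\,\partial\varphi'$ is
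conjugate to $\partial\pm E_{13}\,\varphi\,\partial\varphi'$. Hence
$\beta(d\varphi,d\varphi')=\pm\Car(\varphi\,d\varphi')^p$.

Write $Z_i=\Xi_{i0}$, $\eta_{i0}=d\varphi_i$, and
$$\Xi=\sum_{i,j}Z_i^{p^j}\eta_{ij}+\Delta .$$
Then $\Delta$ involves only the $\omega_\gamma$ and the $\eta_{ij}$ with
$j\geq1$, and $\Car$ is injective on the span of these forms. Let $\mu>0$ be the
least valuation of a coefficient of $\Delta$ or of a bracket $[Z_i,Z_l]$. We must
show that $\mu=\infty$.

Suppose not, and compute \eqref{jacobson} modulo elements of valuation greater
than $\mu$. Brackets of length at least three may be discarded. So may brackets
and $p$-th powers involving a coefficient of $\Delta$, and so may brackets
involving $Z_i^{p^j}$ with $j\geq1$, because $\ad(Z^p)=(\ad Z)^p$. The
contribution of $\sum Z_i^{p^j}\eta_{ij}$ to the first two sums telescopes to
$\sum Z_i^{q/p}\eta_{i,h-2}^p=0$. Writing $\Delta=\sum\Delta_rf_r$ in our basis,
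we are left with
$$\sum_r\Delta_r(\Car f_r)^p\equiv
\sum_{i<l}\pm[Z_i,Z_l]\,\Car(\varphi_i\,d\varphi_l)^p .$$
By Proposition~\ref{curve}(ii), the functions appearing here are linearly
independent over $k_0$. So every coefficient has valuation greater than $\mu$, a
contradiction.
\end{proof}

\subsection{Line bundles of norm zero}

Let $\kappa$ be the separable closure of a finitely generated extension of $k_0$.
Let $K_0$ be the complete extension of $k$ whose valuation ring is the completed
tensor product of $\cO$ with a Cohen ring of $\kappa$. It has the same value group
as $k$, and $\cO_{K_0}/p^{1/p}=\kappa\otimes\ov\cO$. The closed fiber of $\cY$
defines a valuation on $K_0(Y)$. We use the same letter for an element of $\kappa$
and for a chosen lift.

\begin{lemma}\label{normzero}
Let $m\in\kappa-\kappa^p$, let $\alpha=m^{1/p}$, and suppose that
$$T-T^q=\sum_{l=1}^{p-1}y_l\alpha^l,\qquad T\in\kappa(\alpha),\quad
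y_l\in\kappa .$$
Set $x=T^p\in\kappa$. For each $i\in\{1,2,3\}$ there is a $T_m$-torsor on
$Y_{K_0}$, trivial at $y_0$, whose generic class is represented by a unit $u$ of
$K_0(Y)$ with the following properties. Its reduction satisfies
$dm\wedge d\ov u=0$. Modulo $p^{1/p}$, its logarithmic derivative along $Y_0$ is
$\pi^px\,\eta_{i0}$ plus terms of greater valuation.
\end{lemma}

\begin{proof}
Let $K_1=K_0(m^{1/p})$. By Hensel's lemma there is a point of $\cF(\cO_{K_1})$
with parameter $t$ such that $t/\pi$ reduces to $T$ and
$\ell(t)=\pi\sum y_lm^{l/p}$. This logarithm has trace zero, so the norm of the
point is torsion. On the disk $v(t)\geq v(\pi)$ the group law reduces to addition,
and the Galois group acts trivially on $\kappa(\alpha)$. The parameter of the norm
therefore has valuation greater than $v(\pi)$, and so the norm is zero.

The inverse image $\mathcal E$ of the $i$-th copy of $\cF$ in the formal group of
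$J$ is an extension of $\cF$ by a formal torus. Over $\cO$, Cartier duality gives
$\operatorname{Ext}(\cF,\mu_{p^\infty})=\cF^\vee(\cO)$, which is a divisible
group. So there is another such extension $\mathcal E'$, and a homomorphism
$\mathcal E'\to\mathcal E$ over $\cF$ which is multiplication by $p$ on the torus.
Lift our point to $\mathcal E'(\cO_{K_1})$, and let $w$ be the norm of the lift.
It is an $\cO_{K_0}$-point of the torus. The image of the lift in $\mathcal E$ has
norm $pw$. Subtracting $w$, we obtain $P\in J(\cO_{K_1})$ with norm zero and with
component $t$ in $\cF$.

Regard $P$ as a line bundle rigidified along $y_0$. With the trivialization of its
norm, it is a $T_m$-torsor, trivial at $y_0$. Its generic class is the norm $u$ of
a generator at the generic point of the closed fiber. The Galois group acts
trivially on $\cO_{K_1}=\cO_{K_0}[m^{1/p}]$ modulo $\zeta-1$, and
$v(\zeta-1)>1/p$. Thus, modulo $p^{1/p}$, the norm is the $p$-th power. It follows
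that $P$ reduces to a point of $J_0[p]$, and that the logarithmic derivative of $u$
along $Y_0$ is $\dlog P=\sum_jt^{p^{j+1}}\eta_{ij}$. It also follows that $\ov u$
is a $p$-th power in $\kappa(\alpha)(Y_0)$, so that $dm\wedge d\ov u=0$.
\end{proof}

\section{The differential forms attached to a bundle}

\subsection{The curve and the fields}\label{fields}

Let $N=p(p^2+p+1)$. From now on, $\kappa$ is the separable closure of the field
generated over $k_0$ by independent variables
$$a,\ b,\ c,\qquad y_{nl}\quad(1\leq n\leq N,\ 1\leq l\leq p-1).$$
Set
$$e_0=\dlog a\wedge\dlog b\wedge\dlog c,\qquad F_0=F(e_0)=\kappa^p(a,b,c).$$
For each $n$, choose a triple of monomials $(m_n,b_n,c_n)$ obtained from $(a,b,c)$
by an element of $SL_3(\Z)$. We do this in such a way that the exponent vectors of
the $m_n$ represent each point of $\Pee^2(\F_p)$ exactly $p$ times. Let
$\alpha_n=m_n^{1/p}$, and choose $T_n\in\kappa(\alpha_n)$ and $x_n\in\kappa$ with
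\begin{equation}\label{xn}
T_n=T_n^q+\sum_{l=1}^{p-1}y_{nl}\alpha_n^l,\qquad x_n=T_n^p .
\end{equation}
Then $x_n$ lies in $\kappa^p(m_n)$ but not in $\kappa^p$. We put $x_0=T_0=1$.

\begin{lemma}\label{generic}
The elements $x_0,\dots,x_N$ span $F_0$ over $\kappa^p$. Let
$$\mathcal R=\Big\{r\in\kappa^{N+1}:\sum r_n^px_n=0\Big\}.$$
Then $\mathcal R$ and the vectors $\partial r/\partial y_{nl}$, $r\in\mathcal R$,
span a subspace of codimension at most one.
\end{lemma}

\begin{proof}
Consider the $p$ indices belonging to one point of $\Pee^2(\F_p)$. Since the
$y_{nl}$ are independent variables, any $p-1$ of the corresponding $T_n$, together
with $1$, span $\kappa(\alpha_n)$ over $\kappa$. This proves the first statement.
It also shows that for each $n\geq1$ there is an $r\in\mathcal R$ with
$r_n\neq0$.

A vector orthogonal to $\mathcal R$ is of the form $(\lambda(T_n))$, where
$\lambda\colon F_0^{1/p}\to\kappa$ is $\kappa$-linear. Extend
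$D=\partial/\partial y_{nl}$ to $F_0^{1/p}$ so that it kills $a^{1/p}$, $b^{1/p}$
and $c^{1/p}$. By \eqref{xn}, $DT_n=\alpha_n^l$ and $DT_{n'}=0$ for $n'\neq n$.
Differentiating $\sum r_{n'}T_{n'}=0$ gives
$\sum(Dr_{n'})T_{n'}=-r_n\alpha_n^l$. If our vector is also orthogonal to all of
the $Dr$, it follows that $\lambda(\alpha_n^l)=0$ for all $n$ and $l$. Hence
$\lambda$ is determined by $\lambda(1)$.
\end{proof}

Let $g_0=N\cdot g(Y)$ and let $g\geq g_0$. Attach copies $Y_1,\dots,Y_N$ of $Y$,
at the point $y_0$, to distinct points of a smooth curve $Z$ over $k$ of genus
$g-g_0$. The result is a stable curve of compact type. Smooth it over
$k[[\varpi]]$ by substituting algebraically independent power series for the
coordinates of its universal deformation. We obtain a smooth curve $X$ of genus
$g$ over the field $\bk$ of Puiseux series in $\varpi$ over $k$, whose moduli point
is generic over $\Q$.

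Let $K$ be the field of Puiseux series over $K_0$. We give $\bk$ and $K$ the
composite of the $\varpi$-adic and the $p$-adic valuations. Both have value group
$\Q^2$, ordered lexicographically. For $r\in\Q^2$, the \emph{Gauss valuation}
$v_r$ on $K(t)$ is defined by $v_r(\sum f_jt^j)=\min(v(f_j)+jr)$. Its residue field
is $\kappa(s)$, where $s$ is the class of $t$ divided by an element of $\bk$ of
valuation $r$.

Let $L$ be either $K$, or $K(t)$ with a Gauss valuation, and let $\Lambda$ be its
residue field. Then $\cO_L/p^{1/p}=\Lambda\otimes\ov\cO$. For each $n$ there is a
valuation $w_n$ on $L(X)$, obtained by reducing first to $Y_n$ and then to its
closed fiber. It extends the valuation of $L$, has the same value group, and its
valuation ring modulo $p^{1/p}$ is $\Lambda(Y_0)\otimes\ov\cO$.

In any of these valued fields, or in an unramified extension of one, a nonzero
element can be written as $f=cu$, with $c\in\bk^*$ and $u$ a unit. Set
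$\dlog f=\dlog u$, computed modulo $p^{1/p}$ and relative to $\ov\cO$. If
$cu+c'u'=1$, we divide by whichever of $c,c'$ has the smaller valuation and
differentiate, and find that $du\wedge du'=0$. Thus $\dlog$ induces a ring
homomorphism from $H^*$ to differential forms. For $Q\in H^*(L)$, we denote its
image by $\widetilde Q$. It is a closed form on $\Lambda\otimes\ov\cO$, and its
reduction $\ov Q$ is a logarithmic form on $\Lambda$.

\subsection{The connection defined by the Rost invariant}

The group $H^1(X,\mu_p)$ is the sum of the corresponding groups for $Z$ and the
$Y_n$. Choose a basis consisting of a basis for $Z$ and of a copy $\Gamma^n$ of
$\Gamma$ for each $Y_n$. Represent the basis element $\gamma$ by a function
$f_\gamma\in\bk(X)^*$.

Let $\mathcal P$ be a $G_{\ad}$-bundle on $X_L$. The class
$\theta(\mathcal P)\in H^3(L(X))$ has no residues on $X_L$, so it comes from the
\'etale cohomology of $X_L$. By the K\"unneth formula,
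\begin{equation}\label{kunneth}
\theta(\mathcal P)=e+\sum_\gamma Q_\gamma\cdot(f_\gamma),\qquad
e\in H^3(L),\quad Q_\gamma\in H^2(L).
\end{equation}
The class $e$ is the invariant of the fiber of $\mathcal P$ at a point of
$X(\bk)$. The classes $Q_\gamma$ need not be unique. For $j\in\Z/h$, define
$$\Phi^n_{ij}=\sum_{\gamma\in\Gamma_i^n}\tau_\gamma^{p^{j+1}}\,\ov Q_\gamma .$$
Since $\tau_\gamma\in\F_q$, these closed $2$-forms are permuted cyclically by the
Cartier operator:
\begin{equation}\label{cycle}
\Car\Phi^n_{ij}=\Phi^n_{i,j-1}\qquad(j\in\Z/h).
\end{equation}

\begin{proposition}\label{connection}
Suppose that $\ov e\neq0$, and fix $n$.
\begin{enumerate}
\item[\rm (i)] The form $\ov e$ is integrable. For $\gamma\in\Gamma^n_{\rm et}$ we
have $\ov Q_\gamma=\iota_{\xi_\gamma}\ov e$ with $\xi_\gamma\in\fL(\ov e)$, and
$(\partial-\sum\xi_\gamma\omega_\gamma)^p=0$.
\item[\rm (ii)] Suppose further that $\ov Q_\gamma=0$ for all
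$\gamma\in\Gamma^n_{\rm et}$. Then there are commuting elements
$\xi_1,\xi_2,\xi_3\in\fL(\ov e)$ such that
$$\Phi^n_{ij}=\iota_{\xi_i^{p^j}}\ov e\qquad(0\leq j\leq h-3).$$
\end{enumerate}
The forms $\ov Q_\gamma$ in {\rm (i)} and $\Phi^n_{i0}$ in {\rm (ii)} depend only
on $\theta(\mathcal P)$.
\end{proposition}

\begin{proof}
Let $R=\Lambda\otimes\ov\cO$, and let $\Theta$ be the logarithmic derivative of
$\theta(\mathcal P)$ at $w_n$. The functions $f_\gamma$ with
$\gamma\notin\Gamma^n$ reduce to $p$-th powers on $Y_n$. By Lemma~\ref{HT} and the
remark following it,
\begin{equation}\label{Theta}
\Theta=\widetilde e+\sum_{\gamma\in\Gamma^n_{\rm et}}\widetilde Q_\gamma\wedge
\omega_\gamma+\sum_{i,j}\Psi_{ij}\wedge\eta_{ij},\qquad
\Psi_{ij}=\sum_{\gamma\in\Gamma^n_i\cup\Gamma^n_{\rm et}}
t_i(\gamma)^{p^{j+1}}\widetilde Q_\gamma .
\end{equation}

The class $\theta(\mathcal P)$ is a $p$-symbol, so it becomes a symbol over an
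extension of degree prime to $p$ of the henselization at $w_n$. Such an extension
is unramified, because the value group is divisible. Hence
$$\Theta=\dlog u_1\wedge\dlog u_2\wedge\dlog u_3$$
over a ring $R'=\Lambda'\otimes\ov\cO$, with $\Lambda'$ finite and separable over
$\Lambda(Y_0)$. The restriction of $\Theta$ to $\Der R\otimes_RR'$ is
$\widetilde e$, which is nonzero modulo the maximal ideal. Therefore the kernel of
$\Theta$ consists of the derivations killing $u_1,u_2,u_3$, and it is closed under
brackets and $p$-th powers. Its intersection with $\Der R\otimes R'$ is a summand
of corank three, equal to $\cD\otimes R'$, where $\cD$ is the kernel of
$\widetilde e$. So $\widetilde e$ and $\ov e$ are integrable.

The kernel of $\Theta$ also contains a derivation $\partial-\Xi$ with
$\Xi\in\Der R\otimes R'$. Then $\iota_\Xi\widetilde e=\iota_\partial\Theta$. The
functions $\omega_\gamma,\eta_{ij}$ are linearly independent over $R$, so each
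coefficient in \eqref{Theta} is itself a contraction of $\widetilde e$:
$$\widetilde Q_\gamma=\iota_{\Xi_\gamma}\widetilde e,\qquad
\Psi_{ij}=\iota_{\Xi_{ij}}\widetilde e .$$
These forms are closed, so $\Xi_\gamma$ and $\Xi_{ij}$ define elements of
$\fL(\widetilde e)$. We may take
$\Xi=\sum\Xi_\gamma\omega_\gamma+\sum\Xi_{ij}\eta_{ij}$. The derivation
$(\partial-\Xi)^p$ kills $z$ and lies in the kernel of $\Theta$. It therefore lies
in $\cD\otimes R'$, and so it is zero in $\fL(\widetilde e)\otimes k_0(Y_0)$.
Reduction modulo the maximal ideal proves (i).

Give $\fL(\widetilde e)$ the valuation defined by divisibility in the free
$R$-module $\Der R/\cD$. Its finite values are less than $1/p$. Under the
hypothesis of (ii), all of the coefficients of $\Xi$ have positive valuation.
Since $v(\Xi_{i0})\geq p/q$, we also have $\Xi_{i0}^{q/p}=0$. Thus
Lemma~\ref{pcurv} applies. It shows first that $\widetilde Q_\gamma=0$ for
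$\gamma\in\Gamma^n_{\rm et}$, and hence that
\begin{equation}\label{leading}
\Psi_{ij}=\pi^{p^{j+1}}\Phi^n_{ij}+\text{terms of greater valuation}.
\end{equation}
So $\Xi_{i0}$ is represented by $\pi^p$ times a derivation whose reduction $\xi_i$
satisfies $\iota_{\xi_i}\ov e=\Phi^n_{i0}$. The lemma also gives
$[\Xi_{i0},\Xi_{l0}]=0$ and $\Xi_{ij}=\Xi_{i0}^{p^j}$. The elements $\pi^{2p}$ and
$\pi^{p^{j+1}}$, $j\leq h-3$, are nonzero in $\ov\cO$, because
$p^{h-2}/(q-1)<1/p$. Comparing leading terms proves (ii). The last assertion
follows from \eqref{Theta} and \eqref{leading}.
\end{proof}

\subsection{Marked bundles}

\begin{defn}\label{marked}
A collection $(\ov e,\ov Q_\gamma)$ of logarithmic forms on $\kappa$ is
\emph{marked} if $\ov e=e_0$ and if, for every $n$:
\begin{enumerate}
\item[(i)] $\ov Q_\gamma=0$ for all $\gamma\in\Gamma^n_{\rm et}$;
\item[(ii)] there are independent commuting elements $\delta_1,\delta_2$ of
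$\fL(e_0)$ such that
$$\delta_i^p=\delta_i,\qquad\delta_ix_n=0,\qquad
\Phi^n_{i0}=x_n\,\iota_{\delta_i}e_0\qquad(i=1,2).$$
\end{enumerate}
A $G$-bundle or $G_{\ad}$-bundle on $X_K$ is \emph{marked} if the forms obtained
from \eqref{kunneth} are marked.
\end{defn}

By Proposition~\ref{connection}, this condition does not depend on the choice of
the $Q_\gamma$. A bundle defined over $\bk$ is not marked, since for it $e=0$.

\begin{proposition}\label{existence}
For every $d\in\pi_1(G)$ there is a marked $G$-bundle of type $d$ on $X_K$. It can
be chosen to be trivial at some closed point of $X_K$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{normzero} to $m_n$ and $T_n$, with $i=1,2$. We obtain two
$T_{m_n}$-torsors on $(Y_n)_{K_0}$, with generic classes $u_1,u_2$. Multiply them
by the constant torsors $b_n$ and $c_n$. By Lemma~\ref{rost}, the resulting pair
defines a $G$-bundle with invariant $(m_n,b_nu_1,c_nu_2)$, whose fiber at $y_0$ is
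$E(m_n,b_n,c_n)\cong E(a,b,c)$. Glue these bundles to the constant bundle
$E(a,b,c)$ on $Z_{K_0}$. Deformations of bundles on a curve are unobstructed, so
the glued bundle lifts over $K_0[[\varpi]]$ and gives a bundle $\mathcal P$ on
$X_K$.

The class $\theta(\mathcal P)$ specializes on $Y_n$ to $(m_n,b_nu_1,c_nu_2)$. Hence
$$\Theta=\dlog m_n\wedge\dlog(b_nu_1)\wedge\dlog(c_nu_2).$$
By Lemma~\ref{normzero}, the reduction of $\Theta$ is $e_0$. So $\ov e=e_0$, and
condition (i) holds. The part of $\Theta$ involving $dz$ has leading term
$$\pi^px_n\big(-\dlog m_n\wedge\dlog c_n\wedge\eta_{10}
+\dlog m_n\wedge\dlog b_n\wedge\eta_{20}\big).$$
By \eqref{leading}, condition (ii) holds with $\delta_1=b_n\,\partial/\partial b_n$
and $\delta_2=c_n\,\partial/\partial c_n$, where $m_n,b_n,c_n$ is taken as a
$p$-basis of $F_0$ over $\kappa^p$.

The torsor $E(a,b,c)$ is split by $K_0(a^{1/p})$. Choose a closed point of
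$Z_{K_0}$ with this residue field, away from the nodes. It lifts to a closed point
of $X_K$ of degree $p$ at which $\mathcal P$ is trivial. Modifying $\mathcal P$ at
this point by a cocharacter $\lambda$ changes its type by $p\lambda$. It does not
change the generic fiber, and the new bundle is again trivial at the point. As $p$
is prime to the order of $\pi_1(G)$, we obtain every type.
\end{proof}

\section{Rigidity}

\subsection{A height inequality}

Let $\Lambda'\subset\kappa((s))$ be a separable extension of $\kappa(s)$ of degree
at most $p^{4N}$. Let $e$ be an integrable logarithmic $3$-form on $\kappa(s)$,
regular at $0$, with $e(0)=e_0$. We regard it as a form on $\Lambda'$.

\begin{proposition}\label{height}
There is an integer $h_0\geq4$, depending only on $p$, such that the following
holds for $h\geq h_0$. Let $f_1,\dots,f_{4N}\in F(e)\cap\kappa[[s]]$, with
$f_n(0)=x_n$ for $n\leq N$. Suppose that each $f=f_n$ satisfies
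\begin{equation}\label{equation}
fe,\ \Car(fe),\ \Car^2(fe)\ \text{ are closed},\qquad
\Car^3(fe)=f^{q/p^3}e .
\end{equation}
Then all of the $f_n$ lie in $\kappa$, and $e=e_0$.
\end{proposition}

\begin{proof}
For $f\in\Lambda'$, let $\hgt f$ be the degree over $\kappa$ of its polar divisor.
Let $H=\max\hgt f_n$. We say that an element is \emph{small} if its height is at
most $cH$, where $c$ is a constant depending only on $p$. The constant will grow
during a bounded number of steps. It is essential that it does not depend on $h$.

Elements of $\kappa$ are small. Sums, products, quotients and $p$-th roots of small
elements are small. Let $D$ be a derivation of $\kappa$, extended to $\Lambda'$ by
$Ds=0$. If $f$ is small, then so is $Df$. Indeed, let $P(s,f)=0$ be the irreducible
equation of $f$. Its degree in $s$ is at most $\hgt f$, its degree in $f$ is
bounded, and $Df=-P^D(s,f)/P_f(s,f)$, where $P^D$ is obtained by applying $D$ to
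the coefficients. We shall use only the $3+(p-1)N$ partial derivatives with respect
to the variables of \S\ref{fields}.

Choose $z_1,z_2,z_3$ among $f_1,\dots,f_N$ so that their values at $0$ form a
$p$-basis of $F_0$ over $\kappa^p$. Then
$$F(e)=(\Lambda')^p(z_1,z_2,z_3),\qquad e=w\,dz_1\wedge dz_2\wedge dz_3,\qquad
w\in F(e).$$
The main step is to show that $w$ is small.

There are linear combinations $\partial_1,\partial_2,\partial_3$ of
$\partial/\partial a,\partial/\partial b,\partial/\partial c$ with
$\partial_iz_j=\delta_{ij}$. Their coefficients are small and regular at $0$. Put
$f_0=1$, and expand
$$f_n=\sum_If_{nI}^p\,z^I\qquad(0\leq n\leq N),$$
where $I$ runs over $\{0,\dots,p-1\}^3$. The $f_{nI}^p$ are computed from $f_n$ by
Taylor's formula in the $\partial_i$. So the $f_{nI}$ are small and regular at $0$.
By Lemma~\ref{generic}, the matrix $(f_{nI})$ has rank $p^3$ at $0$. Hence the space
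of vectors $r$ with $\sum r_n^pf_n=0$ has a basis whose entries are small and
regular at $0$, and whose values at $0$ form a basis of $\mathcal R$.

For $f\in F(e)$, the form $\Car(fe)$ is a multiple of $e$. Define $\nu_n$ by
$\Car(f_ne)=\nu_ne$. Then $\nu_0=1$, since $e$ is logarithmic, and
$\nu_n\in F(e)$, since $\Car(f_ne)$ is closed. For every relation $r$ we have
$\sum r_n\nu_n=0$. If $D=\partial/\partial y_{n'l}$, then
$$D'=D-\sum_i(Dz_i)\,\partial_i$$
kills $F(e)$, and at $s=0$ it is equal to $D$. Applying it to the preceding
equation gives $\sum(D'r_n)\nu_n=0$. As $r$ runs over our basis, we obtain a system
of linear equations for $(\nu_0,\dots,\nu_N)$ with small coefficients. By
Lemma~\ref{generic} the system has rank at least $N$ at $s=0$, and hence over
$\Lambda'$. Since $\nu_0=1$, Cramer's rule shows that every $\nu_n$ is small.

Let $c_I=\Car(z^Ie)/e$. Since $\nu_n=\sum_If_{nI}c_I$ and the matrix has rank $p^3$,
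the $c_I$ are small. If $w=\sum w_I^pz^I$ and $I^*=(p-1,p-1,p-1)-I$, then
$c_{I^*}=w_I/w$. Therefore
$$w^{1-p}=\sum_Ic_{I^*}^p\,z^I,$$
and $w$ is small.

It follows that, if $f\in F(e)$ is small, then so is $\Car(fe)/e$, since it is a
coefficient in the expansion of $fw$, divided by $w$. Applying this three times and
using \eqref{equation}, we see that $f_n^{q/p^3}$ is small for every $n\leq4N$. In
other words,
$$p^{h-3}H\leq cH$$
for a constant $c$ depending only on $p$. If $p^{h-3}>c$, then $H=0$. An element of
height zero is algebraic over $\kappa$, and so it lies in $\kappa$, as
$\Lambda'\subset\kappa((s))$. Thus the $f_n$, the $z_i$ and $w$ all lie in $\kappa$,
and $e=e(0)=e_0$.
\end{proof}

\emph{For the rest of the paper, we take $h=h_0$.} This fixes $Y$ and $g_0$.

\subsection{Passing from $0$ to $\infty$}

\begin{proposition}\label{step}
Let $\mathcal P$ be a $G_{\ad}$-bundle on $X_{K(t)}$. Choose a decomposition
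\eqref{kunneth}, and let $\ov e,\ov Q_\gamma$ be the resulting forms on $\kappa(s)$
for some Gauss valuation. Suppose that $\ov e$ is regular at $0$ and that the values
of these forms at $0$ are marked. Then $\ov e=e_0$, and the values at $\infty$ are
marked.
\end{proposition}

\begin{proof}
Fix $n$, and write $\Lambda=\kappa(s)$. By Lemma~\ref{regular}, the elements
$\xi_\gamma$ of Proposition~\ref{connection}(i) are regular at $0$, and by
hypothesis they vanish there. Apply Lemma~\ref{pcurv} to the algebra of elements of
$\fL(\ov e)$ which are regular at $0$, with the order of vanishing as valuation. We
find that $\xi_\gamma=0$. Thus $\ov Q_\gamma=0$ for $\gamma\in\Gamma^n_{\rm et}$.

Proposition~\ref{connection}(ii) now gives commuting elements
$\xi_1,\xi_2\in\fL(\ov e)$. They are regular at $0$, where their values are
$x_n\delta_1$ and $x_n\delta_2$. In particular they are independent. We claim that
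$\xi_1^p$ and $\xi_2^p$ lie in their span.

If not, three of the four commuting elements $\xi_1,\xi_2,\xi_1^p,\xi_2^p$ form a
basis of $\fL(\ov e)$ over $F(\ov e)$. The coefficients of the fourth are killed by
this basis, and so they lie in $\Lambda^p$. Clearing denominators and evaluating at
$0$, we obtain a nontrivial relation over $\kappa^p$ among
$$x_n\delta_1,\quad x_n\delta_2,\quad x_n^p\delta_1,\quad x_n^p\delta_2 .$$
This is impossible, because $x_n\notin\kappa^p$. The claim follows.

So $\xi_i^p=M_{i1}\xi_1+M_{i2}\xi_2$ for $i=1,2$. The entries of the matrix $M$ lie
in $F(\ov e)$ and are killed by $\xi_1$ and $\xi_2$. They are regular at $0$, and
$M(0)=x_n^{p-1}\operatorname{Id}$. The system
\begin{equation}\label{eigen}
\lambda_i^p=M_{i1}\lambda_1+M_{i2}\lambda_2\qquad(i=1,2)
\end{equation}
is therefore \'etale at $0$. Its solutions form an $\F_p$-plane in $\kappa[[s]]^2$,
which reduces isomorphically onto $x_n\F_p^2$. Each solution is separable of degree
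at most $p^2$ over $\Lambda$.

Pass to a separable closure of $\Lambda$. The common kernel of $\xi_1$ and $\xi_2$
in $F(\ov e)$ is then separably closed. So $F(\ov e)$ is the sum of the
simultaneous eigenspaces over this subfield, and the pairs of eigenvalues are
solutions of \eqref{eigen}. They form a subgroup, because a product of eigenvectors
is an eigenvector. This subgroup is the whole plane, because $\xi_1$ and $\xi_2$ are
independent.

Let $\lambda=\lambda_i$ be a coordinate of a solution, and let $u$ be a
corresponding eigenvector. Then $\xi_i^{p^j}u=\lambda^{p^j}u$. Contracting the
identity $\dlog u\wedge\ov e=0$ with $\xi_i^{p^j}$ gives
$$\lambda^{p^j}\ov e=\dlog u\wedge\Phi^n_{ij}\qquad(0\leq j\leq h-3).$$
By \eqref{cycle}, the iterated Cartier images of $\lambda\ov e$ are all closed, and
$$\Car^3(\lambda\ov e)=\dlog u\wedge\Phi^n_{i,h-3}=\lambda^{q/p^3}\ov e .$$
Thus $\lambda$ satisfies \eqref{equation}.

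For each $n$, take the four coordinates of the two solutions which reduce to
$(x_n,0)$ and $(0,x_n)$. These $4N$ elements generate an extension of degree at most
$p^{4N}$, and Proposition~\ref{height} applies to them. Hence they are constant, and
$\ov e=e_0$.

Fix $n$ again. The solutions of \eqref{eigen} are now exactly $x_n\F_p^2$, so that
$M=x_n^{p-1}\operatorname{Id}$. Consequently the elements $\delta_i'=\xi_i/x_n$
commute, kill $x_n$, and satisfy $(\delta_i')^p=\delta_i'$. By Lemma~\ref{regular}
they are regular at $\infty$, and their values there satisfy the same relations.

It remains to see that these values are independent. If $\delta$ is a nonzero
$\F_p$-linear combination of $\delta_1'$ and $\delta_2'$, then $\delta^p=\delta$.
Comparing orders of vanishing shows that $\delta(\infty)\neq0$. Suppose that
$\delta_2'(\infty)=f\delta_1'(\infty)$. Commutativity gives
$\delta_1'(\infty)f=0$, and taking $p$-th powers then gives $f^p=f$. So
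$\delta_2'-f\delta_1'$ is such a combination and vanishes at $\infty$, a
contradiction.
\end{proof}

\section{Proof of the theorem}

\subsection{Rational curves of bundles}

We say that two $G_{\ad}$-bundles on $X_K$ are \emph{linked} if they are the fibers
at $0$ and $\infty$ of a bundle on $X\times V$, where $V$ is an open subset of
$\Pee^1_K$ containing these two points.

\begin{proposition}\label{linked}
A bundle which is linked to a marked bundle is marked.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be a family over $V$ with $\mathcal P_0$ marked, and let $t$ be the
coordinate on $\Pee^1$. Choose a decomposition \eqref{kunneth} over $K(t)$. Write
$e$ and the $Q_\gamma$ as sums of symbols whose entries belong to a finite set of
polynomials in $K[t]$. By compatibility with specialization, replacing each
polynomial by its lowest nonzero coefficient gives a decomposition of
$\theta(\mathcal P_0)$. Replacing each by its highest coefficient gives a
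decomposition of $\theta(\mathcal P_\infty)$. The class $e$ has no residue at $t=0$,
since it is the invariant of a torsor over $V$.

Choose $r_1>\dots>r_m$ in $\Q^2$ so as to include every $r$ for which, in one of
these polynomials $\sum f_jt^j$, the minimum of $v(f_j)+jr$ is attained twice. The
reduction of such a polynomial at $v_{r_i}$ is a polynomial in $s$, well defined up
to $k_0^*$. Its terms correspond to the indices at which the minimum is attained.
From the Newton polygon, we see that the lowest term at $r_1$ comes from the lowest
term of the given polynomial, and that the highest term at $r_m$ comes from its
highest term. Moreover the highest term at $r_i$ agrees, up to $k_0^*$, with the
lowest term at $r_{i+1}$.

The value and the residue at $0$ of a product of logarithmic derivatives of
polynomials depend only on their lowest terms. Likewise, those at $\infty$ depend
only on the highest terms. So the forms at $r_1$ satisfy the hypotheses of
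Proposition~\ref{step}. The conclusion of that proposition at $r_i$ gives its
hypotheses at $r_{i+1}$. Its conclusion at $r_m$ says that $\mathcal P_\infty$ is
marked.
\end{proof}

\subsection{Completion of the proof}

Let $U\subseteq\mathcal M_X(G,d)$ be the dense open set of stable bundles whose
automorphism group is the center of $G$. The corresponding stack is a gerbe over
$U$ banded by the center. Hence the adjoint bundle of the universal bundle descends
to $X\times U$ (see \cite{BH2}).

\begin{lemma}\label{dense}
Every dense open subset $U'\subseteq U$ contains a $K$-point whose $G_{\ad}$-bundle
is marked.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be as in Proposition~\ref{existence}. It is trivial on the formal
neighborhood of a closed point $x$, with local parameter $z$. The loop algebra at
$x$ maps onto $H^1(X_K,\ad\mathcal P)$, and the split Lie algebra of $G$ is spanned
by nilpotent elements. So there are nilpotent elements $Z_1,\dots,Z_l$, defined over
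$K(x)$, and integers $n_j$, such that the classes of the $z^{-n_j}Z_j$ span this
cohomology group over $K$. Reglue $\mathcal P$ at $x$ by
$\prod_j\exp(\lambda_jz^{-n_j}Z_j)$, as in \cite{BL}. This gives a family over
$\mathbb A^l_K$ with fiber $\mathcal P$ at the origin. Its classifying map to the
irreducible stack of $G$-bundles of type $d$ is smooth at the origin. Some $K$-point
of $\mathbb A^l$ therefore gives a point of $U'$. The corresponding bundle is linked
to $\mathcal P$ along a line, and so it is marked by Proposition~\ref{linked}.
\end{proof}

Suppose now that $\mathcal M_X(G,d)$ is retract rational over $\bk$. Then the
identity of some dense open set $U'\subseteq U$ factors through an open subset of an
affine space. Choose a marked $K$-point of $U'$, and a $\bk$-point of $U'$. The line
joining their images in the affine space defines a rational map from $\Pee^1_K$ to
$U'$ which passes through both points. Thus the two bundles are linked. By
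Proposition~\ref{linked} the bundle defined over $\bk$ is marked, which is absurd.

Finally, let $X'$ be a complex curve of genus $g$ whose moduli point lies in none of
the countably many proper closed subsets of $M_g$ defined over $\Q$. Both $X$ and
$X'$ are obtained by base change from the geometric generic curve over
$\ov{\Q(M_g)}$. The fields $\bk$ and $\C$ are algebraically closed and have the
cardinality of the continuum, so they are isomorphic over this countable field. Such
an isomorphism carries $\mathcal M_X(G,d)$ to $\mathcal M_{X'}(G,d)$. Hence the
latter is not retract rational, and the theorem is proved. \qed

\appendix
\section*{Appendix: Construction of the auxiliary curve}
\setcounter{section}{1}
\setcounter{subsection}{0}

We prove Proposition~\ref{curve}. The plan is to begin with a curve whose Jacobian
is superspecial, and to add so many nodes that every deformation of this Jacobian is
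induced by a deformation of the curve. Condition (ii) will be the nonvanishing of a
trilinear form, which can be checked before deforming.

\subsection{A trilinear form}

Let $Y_0$ be a smooth projective curve over an algebraically closed field of
characteristic $p$, and let $\eta_i=d\varphi_i$, $i=1,2,3$, be regular exact forms.
At each point we can write $\varphi_i=g_i+\psi_i^p$ with $g_i$ regular. Then
$\Car(\varphi_1d\varphi_2)=\Car(g_1dg_2)$, so that this form is regular. Define
$$T(\eta_1,\eta_2,\eta_3)=\sum\Res(\psi_3^p\,g_1dg_2)
=\Big(\sum\Res\big(\psi_3\Car(\varphi_1d\varphi_2)\big)\Big)^p,$$
where the sums are over the points of $Y_0$. This is a trilinear form on
$\Ker\Car$.

\begin{lemma}\label{alternating}
The form $T$ changes sign under transpositions, and it is alternating on
$\Ker\Car\cap\Img\Car$. If this subspace has dimension three and $T$ is nonzero on
it, then condition {\rm (ii)} of Proposition~\ref{curve} holds.
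\end{lemma}

\begin{proof}
The form $\psi_3^p\,d(g_1g_2)$ is exact, which deals with the first two arguments.
The residue theorem for $\varphi_1\varphi_3\,d\varphi_2$ gives
$T(\eta_1,\eta_2,\eta_3)+T(\eta_3,\eta_2,\eta_1)=0$. If $\omega$ is regular, then
$\sum\Res(\psi_3^p\omega)=\sum\Res(\varphi_3\omega)=0$. So $T(\eta_1,\eta_2,\cdot)$
depends only on the class of $\Car(\varphi_1d\varphi_2)$ modulo $\Img\Car$. For
$p=2$ we have $\Car(\varphi\,d\varphi)=d\varphi$, and hence $T(\eta,\eta,\cdot)=0$ if
$\eta\in\Img\Car$. Finally, a nonzero alternating trilinear form on a
three-dimensional space identifies its second exterior power with its dual. This
gives the last statement.
\end{proof}

The definition extends to a family of stable curves in characteristic $p$. Let
$\psi$ be a class in $H^1(\cO)$ of the Frobenius twist which is killed by the
relative Frobenius. Its pullback is the coboundary of a cochain $g$, and the $dg$
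glue to a form $\eta$. Likewise the relative Cartier images of $g_1dg_2$ glue to a
section of the dualizing sheaf of the twist, and up to sign $T$ is the pairing of
this section with $\psi_3$. This construction commutes with base change. On each
fiber the map $\psi\mapsto\eta$ is injective, since Frobenius is bijective on the
toric part of $H^1(\cO)$. On a nodal fiber, $T$ is the sum of the forms of the
components of the normalization.

Now consider a stable curve over a discrete valuation ring with smooth generic
fiber, and a subspace of $\Ker\Car$ on the generic fiber. Taking the saturated
lattice in the corresponding space of classes $\psi$, we see that \emph{if $T$ is
nonzero on the limit of the subspace, then it is nonzero on the subspace.}

Let $X_1$ be a curve of compact type and genus $3h$ over $\ov\F_p$, chosen as
follows. If $p=2$, its components are copies of the supersingular elliptic curve. If
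$p$ is odd, one component is the Hermitian curve $y^p+y=x^{p+1}$, which has genus
$p(p-1)/2\leq3h$, and the others are supersingular elliptic curves. The Hermitian
curve is superspecial \cite{Ek}, so the Jacobian $J_1$ of $X_1$ is superspecial. Let
$T_1$ be the form $T$ on the space $\omega_{J_1}$ of invariant differentials. The
form of the Hermitian curve is nonzero, by Serre duality, since
$\Car(x\,d(x^{p-1}))=-dx$. For $p=2$, the identity $\Car(\varphi\,d\varphi)=d\varphi$
shows that the form of each component is nonzero.

\begin{lemma}\label{translate}
Let $V\subset\omega_{J_1}$ have dimension three. There is an automorphism of the
polarized $p$-divisible group of $J_1$ which carries $V$ to a subspace on which
$T_1$ is nonzero.
\end{lemma}

\begin{proof}
It suffices to show that the span of the translates of $T_1$ contains every
alternating form. By \cite[Proposition 6.1]{LO}, the polarized $p$-divisible group is
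that of a power of a supersingular elliptic curve, with the product polarization. Its
automorphisms include the unitary matrices over $W(\F_{p^2})$, and so they induce the
finite unitary group on $\omega_{J_1}$. Let $\ell_1,\dots,\ell_{3h}$ be the
coordinates. Because the group contains the permutation matrices, it is enough to
obtain a single form $\ell_i\wedge\ell_j\wedge\ell_l$.

If $p$ is odd, $T_1$ is alternating and nonzero, and we project it to a weight space
of $\{\pm1\}^{3h}$. If $p=2$, we may assume that $T_1=\sum\ell_i^{\otimes3}$. Apply
the unitary transformation which replaces each of $\ell_1,\dots,\ell_4$ by the sum of
the other three. The projection of the result to the weight $(1,1,1,0,\dots,0)$ of
$\mu_3^{3h}$ is $\ell_1\wedge\ell_2\wedge\ell_3$.
\end{proof}

\subsection{Deformations}

A pair of distinct smooth points $u,u'$ of $X_1$, with local parameters, defines the
linear function
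\begin{equation}\label{functional}
\eta\cdot\eta'\mapsto\eta(u)\eta'(u')+\eta(u')\eta'(u)
\end{equation}
on $\Sym^2\omega_{J_1}$. The common kernel of these functions is zero if $p$ is odd.
If $p=2$, it is spanned by the squares of the differentials of the components. In
both cases, multiplication maps it injectively to the quadratic differentials on the
components. Choose finitely many disjoint pairs whose functions have this same common
kernel, even after any one of them is omitted. Identify the two points of each pair,
to obtain a stable curve $X_2$.

Let $S$ be the base of the universal deformation of $X_2$ in characteristic $p$. Let
$\mathfrak m$ be its maximal ideal, and let $xy=t_\nu$ be the local equations at the
nodes. The Raynaud extension of the Jacobian has a principally polarized abelian part
$\cA$ over $S$, which deforms $J_1$. Its Kodaira--Spencer map
$\Sym^2\omega_\cA\to\Omega_S$ is the restriction of that of the Jacobian
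\cite[Chapter III, \S9]{FC}. It is thus multiplication of differentials, if we
identify $\Omega_S(\log\prod t_\nu)$ with the module of quadratic differentials.

\begin{lemma}\label{versal}
The morphism from $S$ to the deformation space $\Def(J_1)$ of the polarized variety
$J_1$ is formally smooth. No $t_\nu$ vanishes identically on its closed fiber.
\end{lemma}

\begin{proof}
Fix $\nu$. We show that the Kodaira--Spencer map is injective modulo
$\mathfrak m\Omega_S$ and $dt_\nu$, which implies both statements.

Let $\nu'\neq\nu$ be one of the new nodes. Consider the constant term of the expansion
of a quadratic differential at $\nu'$, as a multiple of $(dx/x)^2$. On $\Omega_S$ it
takes values in $\mathfrak m$. On $\mathfrak m\Omega_S$ and on
$dt_\nu=t_\nu\dlog t_\nu$ it takes values in $\mathfrak m^2$. A section $\eta$ of
$\omega_\cA$ has an expansion $(\rho+\eta(u)x-\eta(u')y+\cdots)\,dx/x$, where
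$\rho\in\mathfrak m$ and the other two coefficients are given modulo $\mathfrak m$.
Hence, modulo $\mathfrak m^2$, the constant term of $\eta\eta'$ is $-t_{\nu'}$ times
the function \eqref{functional}.

An element of the kernel is therefore killed by all of the chosen functions, with at
most one exception. It also gives the zero quadratic differential on the components
of $X_1$. By the choice of the pairs, it is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curve}]
Let $\mathcal H$ be the reduction of $(\cF\times\cF^\vee)^3$, with its natural
principal polarization. The Ekedahl--Oort stratum defined by $\mathcal H[p]$ is
nonempty, and its closure contains a superspecial point \cite{Oo1}. The group
$\mathcal H$ is minimal, so every geometric point of the stratum has $p$-divisible
group $\mathcal H$ \cite{Oo2}. By the Serre--Tate theorem, we obtain an arc
$$\operatorname{Spec}\ov\F_p[[\tau]]\to\Def(J_1)$$
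whose geometric generic fiber has $p$-divisible group $\mathcal H$. Let $k_0$ be the
algebraic closure of $\ov\F_p((\tau))$.

Verschiebung induces the operator $\Car$ on the invariant differentials of this
generic fiber, and $\Ker\Car\cap\Img\Car$ has dimension three. After a finite base
change, this subspace has a limit $V\subset\omega_{J_1}$. The automorphisms of the
polarized $p$-divisible group act on $\Def(J_1)$, compatibly with the formation of
$V$. By Lemma~\ref{translate}, we may therefore assume that $T_1$ is nonzero on $V$.

By Lemma~\ref{versal}, the arc lifts to an arc in $S$ along which no $t_\nu$ vanishes
identically. Its geometric generic fiber is a smooth curve $Y_0$ over $k_0$. The
$p$-divisible group of the Jacobian of $Y_0$ has a filtration whose quotients are a
multiplicative group, $\cA[p^\infty]$, and an \'etale group. So its local-local part
is $\mathcal H$. The subspace $\Ker\Car\cap\Img\Car$ of $H^0(Y_0,\Omega^1)$ has limit
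$V$, and hence $T$ is nonzero on it. Lemma~\ref{alternating} gives (ii).

It remains to lift $Y_0$. The Kodaira--Spencer map of $\cA$ is a split injection on
$S$. So multiplication maps $\Sym^2\omega_{\mathcal H}$ injectively to the quadratic
differentials on $Y_0$. This is the cotangent map of the morphism from the deformation
space of $Y_0$ over $W(k_0)$ to that of the polarized local-local part. Both spaces are
formally smooth over $W(k_0)$, and so the morphism is formally smooth. Since $\cF$ and
$\cF^\vee$ have different slopes, any principal polarization of $\mathcal H$ is the
natural one for a suitable identification. We can therefore choose a lifting $\cY$ of
$Y_0$ whose local-local part is $(\cF\times\cF^\vee)^3$. This proves (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} A.V. Alekseevskii, \emph{Finite commutative Jordan subgroups of
complex simple Lie groups}, Funct. Anal. Appl. \textbf{8} (1974), 277--279.

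\bibitem{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad.
Sci. Paris S\'er. I \textbf{320} (1995), 335--340.

\bibitem{BH1} I. Biswas and N. Hoffmann, \emph{Some moduli stacks of symplectic
bundles on a curve are rational}, Adv. Math. \textbf{219} (2008), 1150--1176.

\bibitem{BH2} I. Biswas and N. Hoffmann, \emph{Poincar\'e families of $G$-bundles on
a curve}, Math. Ann. \textbf{352} (2012), 133--154.

\bibitem{BHH1} I. Biswas, A. Hogadi, and Y.I. Holla, \emph{The Brauer group of
desingularization of moduli spaces of vector bundles over a curve},
arXiv:1109.4886.

\bibitem{BHH2} I. Biswas, A. Hogadi, and Y.I. Holla, \emph{Unramified Brauer group of
the moduli spaces of $PGL_r(\C)$-bundles over curves}, arXiv:1205.3667.

\bibitem{BHo} I. Biswas and Y.I. Holla, \emph{Brauer group of moduli of principal
bundles over a curve}, J. Reine Angew. Math. \textbf{677} (2013), 225--249.

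\bibitem{BE} S. Bloch and H. Esnault, \emph{The coniveau filtration and
non-divisibility for algebraic cycles}, Math. Ann. \textbf{304} (1996), 303--314.

\bibitem{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math.
IH\'ES \textbf{63} (1986), 107--152.

\bibitem{Co} R. Coleman, \emph{Hodge--Tate periods and $p$-adic abelian integrals},
Invent. Math. \textbf{78} (1984), 351--379.

\bibitem{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces
quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{49} (2016), 371--397.

\bibitem{Ek} T. Ekedahl, \emph{On supersingular curves and abelian varieties}, Math.
Scand. \textbf{60} (1987), 151--178.

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties},
Springer-Verlag, Berlin, 1990.

\bibitem{Ga1} S. Garibaldi, \emph{The Rost invariant has trivial kernel for
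quasi-split groups of low rank}, Comment. Math. Helv. \textbf{76} (2001), 684--711.

\bibitem{Ga2} S. Garibaldi, \emph{Cohomological invariants: exceptional groups and
spin groups}, Mem. Amer. Math. Soc. \textbf{200} (2009), no. 937.

\bibitem{GMS} S. Garibaldi, A. Merkurjev, and J-P. Serre, \emph{Cohomological
Invariants in Galois Cohomology}, University Lecture Series \textbf{28}, Amer. Math.
Soc., 2003.

\bibitem{Gr} R. Griess, \emph{Elementary abelian $p$-subgroups of algebraic groups},
Geom. Dedicata \textbf{39} (1991), 253--305.

\bibitem{KS} A. King and A. Schofield, \emph{Rationality of moduli of vector bundles
on curves}, Indag. Math. \textbf{10} (1999), 519--535.

\bibitem{Ko1} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc.
\textbf{8} (1995), 241--249.

\bibitem{Ko2} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst.
Math. Sci. \textbf{40} (2004), 689--708.

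\bibitem{LO} K.-Z. Li and F. Oort, \emph{Moduli of Supersingular Abelian Varieties},
Lecture Notes in Mathematics \textbf{1680} (1998).

\bibitem{MM} B. Mazur and W. Messing, \emph{Universal Extensions and One Dimensional
Crystalline Cohomology}, Lecture Notes in Mathematics \textbf{370} (1974).

\bibitem{Oe} J. Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en
caract\'eristique $p$}, Invent. Math. \textbf{78} (1984), 13--88.

\bibitem{Oo1} F. Oort, \emph{A stratification of a moduli space of abelian
varieties}, in Moduli of Abelian Varieties, Progr. Math. \textbf{195} (2001),
345--416.

\bibitem{Oo2} F. Oort, \emph{Minimal $p$-divisible groups}, Ann. of Math.
\textbf{161} (2005), 1021--1036.

\bibitem{To} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer.
Math. Soc. \textbf{29} (2016), 883--891.

\bibitem{Voe} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients},
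Ann. of Math. \textbf{174} (2011), 401--438.

\bibitem{Vo} C. Voisin, \emph{Unirational threefolds with no universal codimension 2
cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem{A1} \emph{Stably $\mathbb A^1$-connected varieties that are not
$\mathbb A^1$-connected}, preprint, arXiv:2612.25123.

\bibitem{UDF} \emph{Unramified differential forms and the Noether problem in positive
characteristic}, preprint, arXiv:2612.37591.

\end{thebibliography}
\end{document}
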